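\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}

\title[Isospectral metrics in low dimensions]{Isospectral metrics with different scalar curvature and isospectral deformations in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

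\begin{document}

\begin{abstract}
We show that every closed manifold of dimension at least three with an effective action of a $2$-torus carries two isospectral metrics whose scalar curvatures have different maxima. Examples are $S^3$, $S^4$, and $S^n\times T^2$ for all $n\ge1$. For each $n\ge3$ we construct an isospectral deformation on $S^n\times T^2$ along which the maximum increases strictly. We also construct isospectral deformations of closed four-manifolds, with arbitrarily many parameters.
\end{abstract}

\maketitle

\section*{Introduction}

In how low a dimension can the Laplace spectrum of a closed Riemannian manifold fail to determine its curvature? The integral of the scalar curvature is always a spectral invariant, but its maximum is not. Gordon, Gornet, Schueth, Webb and Wilson \cite{GGSWW} constructed isospectral deformations on $S^n\times T^2$ for $n\ge4$, with a number of parameters of order $n^2$, and found examples with $n=5$ in which the maximum varies. We improve on their theorem in three directions.

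\begin{main}\leavevmode
\begin{enumerate}
\item[(i)] Every closed manifold of dimension at least $3$ with a smooth effective action of $T^2$ carries two isospectral metrics whose scalar curvatures have different maxima. This applies to $S^n\times T^2$ for all $n\ge1$ and to $S^n$ for all $n\ge3$.
\item[(ii)] For every $n\ge3$ there is a smooth family of isospectral metrics $g_t$ on $S^n\times T^2$ such that $\max\scal(g_t)$ is strictly increasing in $t$.
\item[(iii)] For every $n\ge4$ and every $d\ge1$, some closed $n$-manifold carries a smooth $d$-parameter family of isospectral, pairwise non-isometric metrics.
\end{enumerate}
\end{main}

The metrics in (ii), and those in (i) on $T^3$, may be taken real analytic and as $C^\infty$-close as we please to the standard product metric.

The first isospectral deformations, due to Gordon and Wilson \cite{GW}, are locally isometric, as are all examples given by Sunada's method and its extension \cite{Su,DG}. Gordon's torus method \cite{G1} removed this restriction and underlies \cite{GGSWW}. Later it produced deformations of simply connected manifolds \cite{Sch1}, deformations on $S^n$ for $n\ge8$ \cite{G2}, and deformations on $S^7$ and pairs on $S^5$ \cite{Sch3}. Szab\'o \cite{Sz} independently found pairs on spheres of higher dimension. The lowest-dimensional examples with different local geometry have been Schueth's pairs on $S^2\times T^2$ \cite{Sch2}, whose scalar curvatures have the same range \cite[Theorem 2.11]{Sch2}. In dimension three, a recent preprint of Li, Wu and Zhou \cite{LWZ} shows that isospectral sets are compact, so that the spectrum at least bounds the curvature.

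To the best of our knowledge, the following points are new.
\begin{itemize}
\item Isospectral three-manifolds need not be locally isometric, and $S^3$ and $S^4$ carry non-isometric isospectral metrics.
\item The local geometry can change along an isospectral deformation in dimension five. The previous lowest dimension was six.
\item Nontrivial isospectral deformations exist in dimension four, and the dimension puts no bound on their number of parameters.
\item A simply connected six-manifold, $S^3\times S^3$, has a nontrivial isospectral deformation (Remark~\ref{r:s3s3}).
\end{itemize}

The metrics in (i) are not invariant under the torus. They couple its Fourier modes along lines, and we use the classical fact that the phases of the off-diagonal entries of a Jacobi matrix can be changed at will. In dimensions three and four the change of phases depends on the spectral parameter. Part (ii) is a new application of the torus method, in the form of \cite[Proposition 1.8]{Sch2}. Part (iii) is in the spirit of \cite{GW,DG}, and its metrics are locally isometric.

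We do not settle whether isospectral surfaces can have different curvature maxima, whether (ii) holds for $n=1,2$, or whether there are nontrivial isospectral deformations in dimension less than four.

\section*{Construction of isospectral metrics}

\begin{notation}\label{n:forms}
Manifolds are connected. We write $T=\R^2/2\pi\Z^2$, with coordinates $x=(x_1,x_2)$, and $\Delta=\dv\operatorname{grad}$. For a closed manifold $(M,g)$, a real number $\lambda$ and a complex function $u$, put
\[
Q^g_\lambda(u)=\int_M\bigl(|du|_g^2-\lambda|u|^2\bigr)\,dV_g .
\]
Let $\mathcal E$ be a dense subspace of $H^1(M)$. By the min-max principle, the number of eigenvalues of $-\Delta$ below $\lambda$ is the largest dimension of a subspace of $\mathcal E$ on which $Q_\lambda^g$ is negative definite. Two manifolds are therefore isospectral if, for each $\lambda$, some linear bijection between such dense subspaces carries one form $Q_\lambda$ to the other. The bijection may depend on $\lambda$.

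Suppose that $T$ acts effectively on $M$, and let $n=\dim M$. For $m\in\Z^2$, let $u_m$ be the component of $u$ that transforms by the character $e^{im\cdot x}$. We take for $\mathcal E$ the smooth functions with finitely many nonzero components. Since $T$ is abelian, its principal orbits are free. So $M$ contains a \emph{tube} $\Omega\times T$ on which $T$ acts by translation, where $\Omega\subset\R^{n-2}$ is a ball about $0$ with coordinates $y$. After shrinking $\Omega$, any invariant metric on the tube extends to an invariant metric on $M$.
\end{notation}

\begin{lemma}\label{l:phase}
Let $g^+,g^-$ be metrics on $M$ and let $0\ne k\in\Z^2$. Suppose that for each $\lambda$ there are Hermitian forms $D_m$, sesquilinear forms $b_m$ and complex numbers $p_m$ such that, for all $u\in\mathcal E$,
\begin{align*}
Q^{g^+}_\lambda(u)&=\sum_m D_m(u_m)+\re\sum_m p_m\,b_m(u_m,u_{m+k}),\\
Q^{g^-}_\lambda(u)&=\sum_m D_m(u_m)+\re\sum_m \bar p_m\,b_m(u_m,u_{m+k}).
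\end{align*}
Then $g^+$ and $g^-$ are isospectral.
\end{lemma}

\begin{proof}
Fix $\lambda$. Working in both directions along each line $m+\Z k$, choose numbers $\omega_m$ of modulus one with $\bar p_m\omega_m\bar\omega_{m+k}=p_m$. The map $Uu=\sum\omega_mu_m$ is a bijection of $\mathcal E$, and $Q^{g^-}_\lambda(Uu)=Q^{g^+}_\lambda(u)$.
\end{proof}

\begin{definition}[Dimensions three and four]\label{d:low}
For $\zeta=\xi+i\eta$ with $|\zeta|<1/10$, define a positive definite matrix $A(\zeta)$ and a positive number $w(\zeta)$ by
\begin{align*}
n=3:\quad A&=\begin{pmatrix}1+\xi&\xi-\eta\\ \xi-\eta&1-2\eta\end{pmatrix},& w&=1+\xi-2\eta-|\zeta|^2,\\
n=4:\quad A&=\begin{pmatrix}1+2\xi&\xi+\eta\\ \xi+\eta&1+2\eta\end{pmatrix}+|\zeta|^2\begin{pmatrix}1&1\\1&1\end{pmatrix},& w&=1+\xi+\eta .
\end{align*}
Expanding the determinants gives
\begin{equation}\label{e:det}
\det A=w^{n-2}.
\end{equation}
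In both cases
\begin{equation}\label{e:shape}
A=I+\re(\zeta P)+|\zeta|^2P',\qquad w=1+\re(\zeta c)+|\zeta|^2c',
\end{equation}
where $P'$ and $c'$ are real and $P$ is a complex symmetric matrix with $\tr P=(n-2)c$. We have $(P_{11},c)=(1,1+2i)$ for $n=3$, and $(P_{11},c)=(2,1-i)$ for $n=4$.

Fix an invariant metric $g_0$ on $M$ that equals $dy^2+dx^2$ on the tube. For $F\in C_c^\infty(\Omega\times T,\C)$ with $|F|<1/10$, let $g[F]$ equal $g_0$ off the tube and
\[
g[F]=w(F)\Bigl(dy^2+\sum_{j,l}\bigl(A(F)^{-1}\bigr)_{jl}\,dx_j\,dx_l\Bigr)
\]
on the tube.
\end{definition}

\begin{theorem}\label{t:low}
If $F=f(y)e^{iNx_1}$ with $N$ a positive integer, then $g[F]$ and $g[\bar F]$ are isospectral.
\end{theorem}

\begin{proof}
By \eqref{e:det}, the volume element of $g[F]$ on the tube is $w(F)\,dy\,dx$. The tube therefore contributes
\[
\int\Bigl(|\nabla_yu|^2+\sum_{j,l}A(F)_{jl}\,\partial_{x_j}u\,\partial_{x_l}\bar u-\lambda w(F)|u|^2\Bigr)\,dy\,dx
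\]
to $Q_\lambda(u)$. Insert \eqref{e:shape}. The terms that are not linear in $F$, together with the integral over the complement of the tube, make up a $T$-invariant Hermitian form. This form can be written $\sum D_m(u_m)$, and it is the same for $F$ and $\bar F$.

Let $k=(N,0)$. Since $P$ is symmetric, the terms linear in $F$ equal
\[
\re\int F\Bigl(\sum_{j,l}P_{jl}\,\partial_{x_j}u\,\partial_{x_l}\bar u-\lambda c|u|^2\Bigr)dy\,dx
=\re\sum_m p_m\int F\,u_m\,\overline{u_{m+k}}\;dy\,dx,
\]
where $p_m=m^{\mathsf T}P(m+k)-\lambda c$. Replacing $F$ by $\bar F$ in \eqref{e:shape} has the same effect as replacing $(P,c)$ by $(\bar P,\bar c)$. This conjugates each $p_m$, so Lemma~\ref{l:phase} applies.
\end{proof}

\begin{definition}[Dimension at least five]\label{d:high}
Let $n\ge5$, and let $g_0$ be an invariant metric on $M$ that has the form
\[
e^{2\phi(y)}dy^2+(dx_1+y_2\,dy_1)^2+(dx_2+y_2\,dy_3)^2
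\]
on the tube. Call a vector \emph{horizontal} if it is $g_0$-orthogonal to the orbits. Given $\psi\in C_c^\infty(\Omega,\C)$, write $\psi_a=\partial\psi/\partial y_a$ and put
\[
X=e^{-(n-2)\phi}\bigl(\psi_3\,\partial_{y_2}-\psi_2(\partial_{y_3}-y_2\partial_{x_2})\bigr),\qquad Y=Y_1+iY_2=e^{ix_1}X,
\]
with $Y_1,Y_2$ real. The field $X$ is invariant and horizontal, and $\dv Y=0$.

Let $g_\e^\pm$ be the metric that agrees with $g_0$ off the tube and on horizontal vectors, and for which
\[
\partial_{x_1}+\e Y_1,\qquad \partial_{x_2}\pm\e Y_2
\]
are orthonormal and perpendicular to the horizontal vectors. It has the same volume element as $g_0$.
\end{definition}

\begin{theorem}\label{t:high}
The metrics $g_\e^+$ and $g_\e^-$ are isospectral.
\end{theorem}

\begin{proof}
With $L=\partial_{x_1}\mp i\partial_{x_2}$ we have
\[
|du|^2_{g^\pm_\e}=|du|_{g_0}^2+\frac{\e^2}2\bigl(|Xu|^2+|\bar Xu|^2\bigr)+\e\re\bigl(Lu\cdot Y\bar u+Yu\cdot L\bar u\bigr).
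\]
The first two terms define an invariant form that does not depend on the sign. Let $k=(1,0)$. On integrating the last term, only the products of $u_m$ with $\overline{u_{m+k}}$ survive. Since $\dv Y=0$, we can integrate by parts to get
\[
\int\bigl(Lu\cdot Y\bar u+Yu\cdot L\bar u\bigr)dV=\sum_m(2m_1+1\mp2im_2)\int(-iYu_m)\,\overline{u_{m+k}}\;dV .
\]
The two choices of sign give conjugate coefficients, so Lemma~\ref{l:phase} applies.
\end{proof}

\begin{definition}[Deformations]\label{d:def}
For $n\ge3$, write the points of $S^n\subset\mathbb H\oplus\R^{n-3}$ as $(q,s)$, and put $\tau=|s|^2$. Let $\qi,\qj,\qk$ be the quaternion units. For $v\in\mathbb H$ define the $1$-form
\[
\alpha_v=\langle v,q\rangle\,\langle q\qi,dq\rangle .
\]
Fix $\e>0$, and let $h$ be $e^{-2\e^2\tau}$ times the round metric. For $0\le t\le\pi/2$ put $v_1=1$ and $v_2=\qi\cos t+\qj\sin t$, and define a metric on $S^n\times T$ by
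\[
g_t=h+(dx_1+\e\alpha_{v_1})^2+(dx_2+\e\alpha_{v_2})^2 .
\]
\end{definition}

\begin{theorem}\label{t:def}
The metrics $g_t$ are mutually isospectral.
\end{theorem}

\begin{proof}
The metrics are $T$-invariant, so the Fourier modes may be treated separately. For $u=\hat u(q,s)e^{im\cdot x}$ and $v=m_1v_1+m_2v_2$,
\[
Q_\lambda^{g_t}(u)=4\pi^2\int_{S^n}\bigl(|d\hat u-i\e\hat u\,\alpha_v|_h^2+(|m|^2-\lambda)|\hat u|^2\bigr)\,dV_h .
\]
For a unit quaternion $a$, the map $(q,s)\mapsto(aq,s)$ is an isometry of $h$ and pulls $\alpha_v$ back to $\alpha_{\bar av}$. Up to equivalence, the form above therefore depends on $v$ only through $|v|$. But $|v|=|m|$ for all $t$.
\end{proof}

\section*{Scalar Curvature}

We need three standard formulas; see \cite[Chapters 1 and 9]{Be}. The variation of the scalar curvature in the direction $\dot g$ is
\begin{equation}\label{e:lin}
\dv\dv\dot g-\Delta\tr\dot g-\langle\operatorname{Ric},\dot g\rangle .
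\end{equation}
On a manifold $(B,h)$ of dimension $r$,
\begin{equation}\label{e:conf}
\scal(e^{2\phi}h)=e^{-2\phi}\bigl(\scal(h)-2(r-1)\Delta\phi-(r-1)(r-2)|d\phi|^2\bigr).
\end{equation}
Finally, if $\theta_1,\theta_2$ are $1$-forms on $B$, then on $B\times T$
\begin{equation}\label{e:oneill}
\scal\Bigl(h+\sum_l(dx_l+\theta_l)^2\Bigr)=\scal(h)-\frac12\sum_l|d\theta_l|_h^2 ,
\end{equation}
where the wedge product of two orthonormal covectors has norm one.

\begin{proposition}\label{p:low}
In Theorem~\ref{t:low}, one can choose $f$ and $N$ so that
\[
\max\scal(g[F])>\max\scal(g[\bar F]).
\]
\end{proposition}

\begin{proof}
We first work on the flat model $\R^{n-2}\times T$, with $F=f(y)e^{ix_1}$. At $\e=0$ the derivative of $g[\e F]$ is $\dot w\,I_n-(0\oplus\dot A)$, where $\dot w=\re(Fc)$ and $\dot A=\re(FP)$. Its trace is $2\dot w$. By \eqref{e:lin}, the variation of the scalar curvature is
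\[
-\Delta\dot w-\partial_{x_1}^2\dot A_{11}=\re\bigl(c\,(\sigma f-\Delta f)\,e^{ix_1}\bigr),\qquad \sigma=1+P_{11}/c .
\]
For $\bar F$, the constants $c$ and $\sigma$ are conjugated. So if $f$ is periodic or compactly supported, then as $\e\downarrow0$,
\begin{equation}\label{e:max}
\begin{aligned}
\max\scal(g[\e F])&=\e|c|\,\|\sigma f-\Delta f\|_\infty+O(\e^2),\\
\max\scal(g[\e\bar F])&=\e|c|\,\|\bar\sigma f-\Delta f\|_\infty+O(\e^2).
\end{aligned}
\end{equation}

Put $a=\sigma/(\sigma+1)$. This is $(14-2i)/25$ for $n=3$ and $(7+i)/10$ for $n=4$, so $a/\bar a\ne\pm1$. For $f_0=1+a\cos y_1$ we have
\[
\sigma f_0-\Delta f_0=\sigma(1+\cos y_1),\qquad
\bar\sigma f_0-\Delta f_0=\bar\sigma\bigl(1+(a/\bar a)\cos y_1\bigr).
\]
The first function has supremum norm $2|\sigma|$, and the second has a strictly smaller one.

Let $0\le\chi\le1$ be a compactly supported smooth function equal to $1$ near $0$, and let $f=\chi(y/R)f_0$. As $R\to\infty$, the two norms in \eqref{e:max} converge to those for $f_0$. Fix $R$ large and then $\e$ small. The maxima $\mu^+$ and $\mu^-$ in \eqref{e:max} then satisfy $\mu^+>\mu^-\ge0$.

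On $M$, use $F_N=\e f(Ny)e^{iNx_1}$, which is supported in the tube when $N$ is large. The map $(y,x)\mapsto(Ny,Nx)$ is a local homothety from the tube into the model, and its image contains the support of $F$. Hence
\[
\max\scal(g[F_N])\ge N^2\mu^+,\qquad
\max\scal(g[\bar F_N])\le\max\{N^2\mu^-,\ \max\scal(g_0)\}.
\]
For large $N$ the first bound exceeds the second.
\end{proof}

\begin{example}\label{x:t3}
On $T^3=(\R/2\pi\Z)\times T$ no cutoff is needed, because the proof of Theorem~\ref{t:low} works with $\Omega$ replaced by the circle. Take
\[
F=\e\Bigl(1+\frac{14-2i}{25}\cos y\Bigr)e^{ix_1}.
\]
For small $\e>0$, the real analytic metrics $g[F]$ and $g[\bar F]$ are isospectral, and by \eqref{e:max} their maximal scalar curvatures differ. Both tend to the flat metric as $\e\to0$.
\end{example}

The next lemma lets us confine the maximum of the scalar curvature to one orbit. Its last assertion will be used in the final section.

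\begin{lemma}\label{l:peak}
Let $\Omega\subset\R^r$ be a ball about $0$, with $r\ge2$, and let $\kappa,C\ge0$. There is $\phi\in C_c^\infty(\Omega)$ such that, for $h=e^{2\phi}dy^2$, the function $S=\scal(h)-\kappa e^{-4\phi}$ attains its maximum at a single point $y_0$, and $S(y_0)>C$. Moreover, no nontrivial orthogonal map of $T_{y_0}\Omega$ preserves the germ of $S\circ\exp_{y_0}$ at $0$.
\end{lemma}

\begin{proof}
A compactly supported radial function with integral zero is the Laplacian of a compactly supported radial function. So there is a radial $\chi_0\in C_c^\infty(\R^r)$ for which $-\Delta\chi_0$ has a unique maximum, located at $0$, which is positive and nondegenerate. Add to $\chi_0$ a small multiple of a compactly supported function whose Laplacian near $0$ is $\sum_{l=1}^r(lz_l^2+z_l^3)$, and call the result $\chi$. Then $-\Delta\chi$ still has a unique, positive, nondegenerate maximum at $0$. Its Hessian there has simple eigenvalues, and its third derivative along each eigenvector is nonzero.

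Take $\phi=N^{-3/2}\chi(Ny)$ and use the coordinates $z=Ny$. As $N\to\infty$ we have $N^2h\to dz^2$ and, by \eqref{e:conf}, $N^{-1/2}S\to-2(r-1)\Delta\chi$, uniformly with all derivatives. For large $N$, then, $S$ has a unique maximum, which exceeds $C$. In normal coordinates at that point, its second and third derivatives have the properties just listed. An orthogonal map preserving the Hessian acts by $\pm1$ on each eigenvector, and the third derivatives exclude $-1$.
\end{proof}

\begin{proposition}\label{p:high}
In Theorem~\ref{t:high}, one can choose $g_0$, $\psi$ and $\e$ so that
\[
\max\scal(g_\e^+)>\max\scal(g_\e^-).
\]
\end{proposition}

\begin{proof}
Start from a metric as in Definition~\ref{d:high} with $\phi=0$, and then change $\phi$ inside the tube. By \eqref{e:oneill}, the scalar curvature there is $\scal(e^{2\phi}dy^2)-e^{-4\phi}$. By Lemma~\ref{l:peak} we may arrange that $\scal(g_0)$ attains its maximum over $M$ only on one orbit $O=\{y_0\}\times T$. Choose $\psi$ so that at $y_0$
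\[
d\psi=0,\qquad \psi_{13}=1,\qquad \psi_{22}+\psi_{33}=i .
\]
Then $Y$ vanishes on $O$.

Let $Z_l=\partial_{x_l}$. With indices raised by $g_0$, the derivative of $g^\pm_\e$ at $\e=0$ is
\[
\dot g=-(Z_1\otimes Y_1+Y_1\otimes Z_1)\mp(Z_2\otimes Y_2+Y_2\otimes Z_2).
\]
This tensor is trace free and vanishes on $O$, so on $O$ the expression \eqref{e:lin} reduces to $\dv\dv\dot g$. For a Killing field $Z$ and a divergence-free field $W$,
\[
\dv\dv(Z\otimes W+W\otimes Z)=\dv\bigl([Z,W]+2\nabla_WZ\bigr)=2\dv\nabla_WZ .
\]
At a zero of $W$ this equals $-(dZ^\flat)_{ab}\nabla^aW^b$. Here $dZ_1^\flat=dy_2\wedge dy_1$ and $dZ_2^\flat=dy_2\wedge dy_3$. The variation of the scalar curvature on $O$ is therefore
\[
-e^{-n\phi}\Bigl(\re(e^{ix_1}\psi_{13})\pm\im\bigl(e^{ix_1}(\psi_{22}+\psi_{33})\bigr)\Bigr)=-(1\pm1)\,e^{-n\phi(y_0)}\cos x_1 .
\]
The right derivative of the maximum of a smooth family of functions is the maximum of the derivative over the set of maximum points. Thus, as $\e\downarrow0$,
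\[
\max\scal(g_\e^\pm)=\max\scal(g_0)+(1\pm1)\,e^{-n\phi(y_0)}\e+o(\e).\qedhere
\]
\end{proof}

\begin{proposition}\label{p:def}
For small $\e$, the metrics of Definition~\ref{d:def} satisfy
\[
\max\scal(g_t)=n(n-1)+\e^2\Bigl(4(n-1)(n-3)-\frac32+\frac12\sqrt{1+3\sin^2t}\Bigr).
\]
\end{proposition}

\begin{proof}
First let $n=3$, so that $h$ is round. Let $\sigma_1,\sigma_2,\sigma_3$ be the orthonormal coframe dual to $q\qi,q\qj,q\qk$. Then $\alpha_v=\langle v,q\rangle\sigma_1$ and $d\sigma_1=-2\sigma_2\wedge\sigma_3$. With $E_l=|d\alpha_{v_l}|^2$ we get
\begin{equation}\label{e:E}
E_l=4\langle v_l,q\rangle^2+\langle v_l,q\qj\rangle^2+\langle v_l,q\qk\rangle^2=1+3\langle v_l,q\rangle^2-\langle v_l,q\qi\rangle^2 .
\end{equation}
For $q=q_0+q_1\qi+q_2\qj+q_3\qk$ this gives
\[
E_1+E_2=2+\bigl[3q_0^2-(q_0\cos t+q_3\sin t)^2\bigr]+\bigl[3(q_1\cos t+q_2\sin t)^2-q_1^2\bigr].
\]
Each bracket is a binary quadratic form with trace $2$ and determinant $-3\sin^2t$. The minimum of $E_1+E_2$ on $S^3$ is therefore
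\[
\kappa_t=3-\sqrt{1+3\sin^2t}\in[1,2],
\]
and \eqref{e:oneill} finishes the case $n=3$.

Now let $n>3$. For the round metric, $\Delta\tau=2(n-3)-2(n+1)\tau$ and $|d\tau|^2=4\tau(1-\tau)$. By \eqref{e:conf},
\[
\scal(h)=S_0-2(n-1)(n+2)\e^2\tau+O(\e^4\tau),\qquad S_0=n(n-1)+4(n-1)(n-3)\e^2 .
\]
So $\scal(h)\le S_0-\e^2\tau$ for small $\e$.

Restricting a form to the $3$-sphere $\{s=\text{const}\}$, whose radius in the round metric is $\sqrt{1-\tau}$, does not increase its norm. Also $h$ is at most the round metric. Hence $\sum_l|d\alpha_{v_l}|_h^2\ge(1-\tau)\kappa_t$, and \eqref{e:oneill} gives
\[
\scal(g_t)\le S_0-\e^2\tau-\tfrac12\e^2(1-\tau)\kappa_t\le S_0-\tfrac12\e^2\kappa_t .
\]
Along $\{s=0\}$ the forms $d\alpha_{v_l}$ annihilate the normal directions. So equality holds at the points of $\{s=0\}$ where $E_1+E_2=\kappa_t$.
\end{proof}

\begin{remark}\label{r:s3s3}
Take $n=3$ and replace the factor $T$ by the unit sphere $S^3\subset\C^2$, with coordinates $(z_1,z_2)$ and standard rotation fields $Z_1,Z_2$. Define $g_t$ on $S^3\times S^3$ by
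\[
|du|^2=\Bigl|d'u-\e\sum_l(Z_lu)\,\alpha_{v_l}\Bigr|^2+|d''u|^2,
\]
where $d'$ and $d''$ are the differentials along the two factors. The proof of Theorem~\ref{t:def} shows that these metrics are isospectral. The fibers over the first factor are totally geodesic, and O'Neill's formula gives
\[
\scal(g_t)=12-\tfrac12\e^2\bigl(|z_1|^2E_1+|z_2|^2E_2\bigr).
\]
The integrals of $E_l$ and $E_l^2$ do not depend on $t$. By \eqref{e:E}, the symmetric matrices $K_l$ of the quadratic forms $E_l-1$ satisfy $\tr K_l=2$ and $\tr K_1K_2=-6\cos^2t$. The integral over $S^3$ of the product of these two forms is a positive multiple of $\tr K_1\tr K_2+2\tr K_1K_2$. So $\int\scal(g_t)^2$ is strictly increasing in $t$, and the $g_t$ are pairwise non-isometric.
\end{remark}

\section*{Large-Dimensional Families}

For part (iii) we use torus bundles whose monodromy permutes the nonzero Fourier modes freely.

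\begin{notation}\label{n:bundle}
Fix $n\ge4$ and $\nu\ge2$. Choose $\nu$ hyperbolic matrices in $SL_2(\Z)$ whose $2\nu$ fixed points in $\R P^1$ are distinct. Sufficiently high powers $\gamma_1,\dots,\gamma_\nu$ of them freely generate a Schottky group $\Gamma$, all of whose nontrivial elements are hyperbolic. In particular, no $\gamma\ne1$ in $\Gamma$ has the eigenvalue $1$.

Let $B$ be the product of a closed orientable surface of genus $\nu$ with a torus of dimension $n-4$. Choose a surjection $\pi_1(B)\to\Gamma$, and let $\hat B\to B$ be the associated covering with deck group $\Gamma$. By Lemma~\ref{l:peak}, $B$ has a metric $h$ whose scalar curvature is maximal at a single point $y_0$, and such that no nontrivial orthogonal map preserves the germ of $\scal(h)\circ\exp_{y_0}$.

Using a partition of unity, choose inner products $H_y$ of determinant one on $\R^2$, depending smoothly on $y\in\hat B$, such that
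\[
H_{\gamma y}(\gamma\xi,\gamma\xi)=H_y(\xi,\xi)\qquad(\gamma\in\Gamma,\ \xi\in\R^2).
\]
We arrange that $H$ is constant near each lift of $y_0$, and that for those lifts the only linear isometries of $(T,H_y)$ are $\pm1$.

A \emph{cocycle} is a map $\beta:\Gamma\to\R^2$ with $\beta(\gamma\gamma')=\beta(\gamma)+\gamma\beta(\gamma')$. Its values on $\gamma_1,\dots,\gamma_\nu$ can be prescribed arbitrarily and determine it. Each cocycle gives a free isometric action
\[
\gamma(y,x)=(\gamma y,\ \gamma x+\beta(\gamma))
\]
of $\Gamma$ on $(\hat B\times T,\ h+H_y)$. The quotient is a closed Riemannian $n$-manifold $M_\beta$.

Choose $\rho\in C_c^\infty(\hat B)$ with $\sum_\gamma\rho(\gamma^{-1}y)=1$. The map
\[
(y,x)\mapsto\Bigl(y,\ x+\sum_\gamma\rho(\gamma^{-1}y)\beta(\gamma)\Bigr)
\]
descends to a diffeomorphism $M_0\to M_\beta$. In this way the $M_\beta$ form a smooth family of metrics on $M_0$.
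\end{notation}

\begin{theorem}\label{t:bundle}
The spectrum of $M_\beta$ does not depend on $\beta$.
\end{theorem}

\begin{proof}
A function $u=\sum_m\hat u_m(y)e^{im\cdot x}$ on $\hat B\times T$ descends to $M_\beta$ if and only if
\begin{equation}\label{e:equiv}
\hat u_{\gamma^{\mathsf T}m}(y)=e^{im\cdot\beta(\gamma)}\,\hat u_m(\gamma y)\qquad\text{for all }\gamma\text{ and }m .
\end{equation}
The transposed group acts freely on $\Z^2\setminus\{0\}$. Let $\mathcal R$ be a set of representatives for its orbits. We may prescribe any $\hat u_0\in C^\infty(B)$ and any $\hat u_m\in C_c^\infty(\hat B)$ for $m\in\mathcal R$, almost all zero, and then \eqref{e:equiv} determines the remaining coefficients.

The resulting functions $u$ are the sums of the $\Gamma$-translates of trigonometric polynomials in $x$ with coefficients in $C_c^\infty(\hat B)$. They are therefore dense in $H^1(M_\beta)$. Apply Parseval's identity on the fibers over a fundamental domain, and use \eqref{e:equiv} to unfold each orbit. This gives
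\begin{align*}
\frac{Q_\lambda(u)}{4\pi^2}={}&\int_B\bigl(|d\hat u_0|^2-\lambda|\hat u_0|^2\bigr)dV_h\\
&+\sum_{m\in\mathcal R}\int_{\hat B}\Bigl(|d\hat u_m|^2+\bigl(H_y^{-1}(m,m)-\lambda\bigr)|\hat u_m|^2\Bigr)dV_h .
\end{align*}
Neither the prescribed data nor the right side involves $\beta$.
\end{proof}

\begin{proposition}\label{p:bundle}
If $M_\beta$ and $M_{\beta'}$ are isometric, then for some $c\in\R^2$ and some choice of sign,
\[
\beta'(\gamma)\equiv\pm\beta(\gamma)+(1-\gamma)c\pmod{2\pi\Z^2}\qquad\text{for all }\gamma\in\Gamma .
\]
\end{proposition}

We postpone the proof and deduce the Main Theorem.

\begin{proof}[Proof of Main Theorem]
Part (i) follows from Theorem~\ref{t:low} and Proposition~\ref{p:low} in dimensions three and four, and from Theorem~\ref{t:high} and Proposition~\ref{p:high} in higher dimensions. Part (ii) follows from Theorem~\ref{t:def} and Proposition~\ref{p:def}.

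For (iii), take $2\nu-2\ge d$ and consider the cocycles with $\beta(\gamma_1)=0$. Modulo $2\pi\Z^2$, they are parametrized by $(\beta(\gamma_2),\dots,\beta(\gamma_\nu))$ in a torus of dimension $2\nu-2$. If two of them give isometric manifolds, the vector $c$ of Proposition~\ref{p:bundle} satisfies $(1-\gamma_1)c\equiv0$. Since $1-\gamma_1$ is invertible over $\R$, this leaves finitely many $c$ modulo $2\pi\Z^2$. The two parameters thus lie in one orbit of a fixed finite group of affine maps of the torus. A small ball about a generic point meets each orbit at most once. The manifolds parametrized by this ball are pairwise non-isometric, and they are isospectral by Theorem~\ref{t:bundle}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bundle}]
Since $\det H=1$, the scalar curvature of $h+H_y$ is
\[
\scal(h)-\frac14\sum_a\tr\bigl((H^{-1}e_aH)^2\bigr),
\]
where $\{e_a\}$ is an orthonormal frame on $\hat B$. The sum is nonnegative and vanishes near the lifts of $y_0$. So the scalar curvature of $M_\beta$ is maximal exactly on the fiber over $y_0$, and an isometry $M_\beta\to M_{\beta'}$ carries this fiber to the corresponding one.

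Both manifolds have the same Riemannian universal covering $\tilde B\times\R^2$. Lift the isometry to an isometry $\Phi$ of this covering that preserves a plane $\Pi=\{\tilde y_0\}\times\R^2$ over $y_0$. The restriction of $\Phi$ to $\Pi$ covers an isometry of the flat fiber, so it has the form $x\mapsto\pm x+c$.

Near $\Pi$ the metric is a product, and its scalar curvature is $\scal(h)$. At a point of $\Pi$, the differential of $\Phi$ therefore induces an orthogonal map of the normal space $T_{\tilde y_0}\tilde B$ that preserves the germ of $\scal(h)\circ\exp$. By the choice of $h$, this map is the identity.

Now $(y,x)\mapsto(y,\pm x+c)$ is an isometry of $\tilde B\times\R^2$ with the same value and differential as $\Phi$ at a point of $\Pi$. Hence it equals $\Phi$. Conjugation by it turns $x\mapsto\gamma x+\beta(\gamma)$ into $x\mapsto\gamma x\pm\beta(\gamma)+(1-\gamma)c$. Since $\Phi$ conjugates the deck group of $M_\beta$ to that of $M_{\beta'}$, the congruence follows.
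\end{proof}

\end{document}
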